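\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}

\title{Ramanujan Graphs of All Sizes in Polynomial Time,\\ Uniformly in the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that constructs a simple, non-bipartite, $d$-regular Ramanujan graph on $n$ vertices, for every $d$ above an absolute constant and every $n>d$ with $nd$ even. Its running time is a fixed polynomial in $n$, whatever the degree. The nontrivial eigenvalues are in fact at most $(2-n^{-1/2-\epsilon})\sqrt{d-1}$ in absolute value. The graph is built one edge at a time, and the analysis has three parts:
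(1) an exact formula for the effect of an edge on the moments of two matrices that guard the two ends of the spectrum,
(2) a potential function that keeps these moments close to the solution of a triangular system of differential equations, and
(3) a bias in the choice of edges that pushes both ends inward at once.
A separate barrier argument handles the densest graphs.
\end{abstract}

\section{Introduction}

A $d$-regular graph is Ramanujan if its nontrivial eigenvalues lie in $[-2\sqrt{d-1},2\sqrt{d-1}]$. By the Alon--Boppana theorem \cite{nilli}, no smaller fixed interval works for infinitely many graphs. Marcus, Spielman and Srivastava \cite{mss4} proved that bipartite Ramanujan multigraphs exist for all degrees and sizes. They noted three limitations of their argument: it does not control the least eigenvalue of a non-bipartite graph, it allows multiple edges, and it gives no efficient construction. In this paper we remove all three at once, for every size and every degree above an absolute constant.

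The difficulty is uniformity. When $d$ is small compared to $n$, the extreme eigenvalues of a random regular graph fluctuate around the Ramanujan threshold, so a construction must be accurate to within a power of $n$. Our main technical contribution is that a few traces and diagonal entries suffice for this accuracy. They obey a closed system of inequalities whose constants do not depend on $d$. Our second contribution is a way to cross the threshold while the graph is being built, so that it needs no repair afterwards.

\subsection{Summary of Results}

For a regular graph $G$, let $\lambda(G)$ be the norm of its adjacency matrix on the orthogonal complement of the all-ones vector $\one$.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there are a constant $d_0$ and a deterministic algorithm with the following property. Given integers $n>d\ge d_0$ with $nd$ even, it outputs a simple $d$-regular graph $G$ on $n$ vertices with
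\[
\lambda(G)\le\bigl(2-n^{-1/2-\epsilon}\bigr)\sqrt{d-1}.
\]
It uses $O_\epsilon(n^{C})$ bit operations, where $C$ is an absolute constant.
\end{theorem}

For each fixed $d\ge3$, Theorem 1.1 of \cite{oai} gives a deterministic algorithm that constructs a simple $d$-regular graph with $\lambda<2\sqrt{d-1}$ on every even number $n\ge n_0(d)$ of vertices, in time $O_d(n^{k_d})$. Applying it to the finitely many degrees below $d_0$ yields the following.

\begin{corollary}\label{cor:main}
There are an absolute constant $n_0$ and a single deterministic algorithm, running in time polynomial in $n$, that constructs a simple non-bipartite $d$-regular Ramanujan graph on $n$ vertices for every even $n\ge n_0$ and every $3\le d<n$.
\end{corollary}

The proof of Theorem \ref{thm:main} does not depend on \cite{oai} or on any result about random regular graphs. The constants $d_0$ and $n_0$ are very large. We do not decide whether Ramanujan graphs exist for every feasible pair with $n<n_0$, and our graphs are not strongly explicit.

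\subsection{Related Work}

The first Ramanujan families were arithmetic, and require $d-1$ to be a prime power \cite{lps,margulis,morgenstern}. Interlacing families gave bipartite examples of all degrees \cite{mss1} and all sizes \cite{mss4}, and Cohen \cite{cohen} made the latter construction run in polynomial time.

Without bipartiteness, Friedman \cite{friedman} proved that random regular graphs of fixed degree are nearly Ramanujan. A positive proportion are now known to be exactly Ramanujan when $d$ is fixed \cite{hmy}, when $n^{c}\le d\le n^{1/3-c}$ \cite{bhky,hy}, and when $n^{2/3+c}\le d\le n/2$ \cite{he}. These results are not constructive. In the first two ranges $\lambda/\sqrt{d-1}$ is typically within $n^{-2/3+o(1)}$ of $2$, so a random graph does not meet the bound of Theorem \ref{thm:main}. Deterministic constructions that lose a small error term were given in \cite{mop,alon} for fixed degree and in \cite{wlz} for large degree.

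The closest work is \cite{oai}, which reaches the exact threshold for fixed $d$ and explicitly makes no claim of a running time polynomial jointly in $n$ and $d$. It also pairs half-edges one at a time by the method of conditional expectations \cite{raghavan}. The matrices $Q_\pm$ below and their update (Lemma \ref{lem:step}) appear there, as does the idea of biasing a choice to improve both ends of the spectrum. The analysis in \cite{oai} compares inverses entry by entry with sums over nonbacktracking paths, and then repairs the finished graph by switchings. We use neither step. We also draw on the barrier method of \cite{bss}, on the method of characteristics for resolvents \cite{vsw}, and on the fact, proved for dense random graphs in \cite{he}, that forbidding multiple edges contracts the spectrum by a factor of about $1-d/2n$.

\subsection{Outline of the Paper}

In Section \ref{sec:prelim} we attach two matrices $Y_\pm$ to a partially built graph. They are indexed by its free half-edges, and the graph can be finished as soon as both have small norm. Under the addition of random edges, the moments $\mu_k$ of either matrix evolve approximately by
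\[
\dot\mu_1=\mu_1\mu_2,\qquad \dot\mu_2=\mu_2^2-\mu_2+2\mu_1\mu_3 .
\]
We start with $\mu_2$ slightly below $1$. Aiming below the Ramanujan bound forces $\mu_1$ to start slightly above $0$. If we can bring $\mu_1$ down to $0$ in time, then $\mu_2$ decays and the process succeeds.

Section \ref{sec:potential} defines a potential function that enforces this behavior. Section \ref{sec:steer} shows how $\mu_1$ is brought down: by a small bias when $d$ is below roughly $\sqrt n$, and by the exclusion of multiple edges when it is above. Section \ref{sec:drift} bounds the expected increase of the potential. Section \ref{sec:dense} treats degrees close to $n$, and Section \ref{sec:final} assembles the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Partial Graphs}

A \emph{partial graph} is a simple graph on $n$ vertices with maximum degree at most $d$. Let $A$ be its adjacency matrix. Vertex $v$ carries $\delta_v=d-\deg v$ free half-edges, and there are $m=\sum_v\delta_v$ in all. Let $S$ be the $n\times m$ incidence matrix of vertices and free half-edges, and set
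\[
P=I-\one\one^T/m,\qquad X=SP,\qquad \Sigma=XX^T=\operatorname{diag}(\delta)-\delta\delta^T/m .
\]
For parameters $0<u<1$ and $r>0$, and a sign $s=\pm1$, define
\[
Q_s=rI-s(A+\delta\delta^T/m)-u\Sigma,\qquad Y_s=(1-u^2)X^TQ_s^{-1}X-uP .
\]
We regard $Q_s$ as an operator on $\one^\perp$, which it preserves. The graph is \emph{feasible} if $Q_+$ and $Q_-$ are positive definite. In that case $Y_s\one=0$ and $Y_s\succeq-uP$. We usually drop the subscript $s$, and write $Z=Y^2$ and $Z_a=Z_{aa}$.

A pair $e=(a,b)$ of free half-edges is \emph{admissible} if they lie at distinct, nonadjacent vertices. Primes denote quantities after the pair is joined. In particular $P'$ is the projection onto the vectors that vanish on $e$ and sum to zero. For a matrix $B$, we write $B_{\cdot e}$ for its two columns indexed by $e$, and $B_e$ for the $2\times2$ principal submatrix. Put
\[
J=\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad T=\Bigl(sJ-Y_e-\frac sm\one\one^T\Bigr)^{-1}.
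\]

\begin{lemma}[Adding an edge]\label{lem:step}
Suppose the graph is feasible, $m\ge10$, and the entries of $Y_\pm$ are at most $1/10$ in absolute value. Then joining any admissible pair gives a feasible graph, and
$Y'=P'(Y+Y_{\cdot e}TY_{\cdot e}^T)P'$.
\end{lemma}

\begin{proof}
Let $C=P_e^{-1}=I+\one\one^T/(m-2)$. Then $P'=P-P_{\cdot e}CP_{\cdot e}^T$ and $X'=XP'$, so $\Sigma'=\Sigma-X_{\cdot e}CX_{\cdot e}^T$. The matrix $A+\delta\delta^T/m$ equals $dI-\Sigma$ minus the Laplacian of the graph. It follows that
\[
Q'=Q-X_{\cdot e}WX_{\cdot e}^T,\qquad W=(sJ-uI)C,\qquad (1-u^2)\bigl(W^{-1}-X_{\cdot e}^TQ^{-1}X_{\cdot e}\bigr)=T^{-1}.
\]
Both $W$ and $T$ have negative determinant, so $\det Q'>0$. As $W$ has only one positive eigenvalue, $Q'$ has at most one nonpositive eigenvalue. Hence $Q'\succ0$. The formula for $Y'$ follows from the Woodbury identity and $P'P_{\cdot e}=0$.
\end{proof}

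\begin{lemma}[Trace formula]\label{lem:trace}
In the setting of Lemma \ref{lem:step}, let $H_i=(Y^{i+1})_e-sJ(Y^i)_e$. Then
\[
\tr Y'^k-\tr Y^k=\sum_{j=1}^k\frac kj\sum_{\substack{k_1+\dots+k_j=k\\ k_i\ge1}}\tr\bigl(TH_{k_1}\cdots TH_{k_j}\bigr).
\]
\end{lemma}

\begin{proof}
Let $U=Y+s\one\one^T/m$, so that $U\one=s\one$ and $T=(sJ-U_e)^{-1}$. Let $U'$ be the restriction of $U+U_{\cdot e}TU_{\cdot e}^T$ to the remaining half-edges. One checks that $U'\one=s\one$ and $P'U'P'=Y'$. Thus $U'=Y'+s\one\one^T/(m-2)$.

Add $zsJ-I$ to the $e$-block of $I-zU$. That block becomes $zT^{-1}$, and its Schur complement is $I-zU'$. Computing the determinant in two ways gives
\[
\det(I-zU')\det(zT^{-1})=\det(I-zU)\det\Bigl(I+(zsJ-I)\sum_{i\ge0}z^i(U^i)_e\Bigr).
\]
Since $(U^{i+1})_e-sJ(U^i)_e=H_i$ for $i\ge1$, the last matrix equals $z(T^{-1}-\sum_{i\ge1}z^iH_i)$. Therefore $\det(I-zY')/\det(I-zY)=\det(I-\sum_{i\ge1} z^iTH_i)$. Take logarithms and compare coefficients.
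\end{proof}

\begin{lemma}[Completion]\label{lem:complete}
Suppose the graph is feasible, $m$ is even, $u\le1/10$, $\|Y_\pm\|\le1/3$, and $(d+1)\max_v\delta_v\le m/10$. Then it can be extended in polynomial time to a simple $d$-regular graph with $\lambda<r$.
\end{lemma}

\begin{proof}
Join admissible pairs for as long as possible. At any time, a given half-edge is inadmissible with at most $m/10$ of the $m$ half-edges. So if we are stuck with $a$ and $b$ still free, we have made at least $0.45m$ pairs. Among them is a pair $\{x,y\}$ both of whose ends are admissible with both $a$ and $b$. Replace it by $\{a,x\}$ and $\{b,y\}$, and continue.

Let $\Pi$ be the permutation matrix of the final pairing, and $A_1$ the final adjacency matrix. On $\one^\perp$ we have $rI-sA_1=Q_s-X(s\Pi-uI)X^T$. This is positive definite because $(1+u)\|X^TQ_s^{-1}X\|\le(1/3+u)/(1-u)<1$.
\end{proof}

\subsection{Parameters}

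Fix $0<\beta\le10^{-4}$. We choose an even integer $K$ large in terms of $\beta$, and then $d_0$ large in terms of $K$. From now on $n>d\ge d_0$. Constants in $O(\cdot)$ may depend on $\beta$ and $K$. We write $f\lesssim g$ if $f\le n^{C/K}g$ for an absolute constant $C$. Set
\[
\Lambda=n^{1/(2K^2)},\qquad \eta=n^{-\beta/24}.
\]
A quantity is \emph{negligible} if its absolute value is $\lesssim\eta$. It is then smaller than $\Lambda^{-10}$.

Until Section \ref{sec:dense} we assume $d\le n^{1-\beta}$, and distinguish two cases:
\[
\begin{array}{llll}
\text{\emph{sparse}:}& d\le n^{1/2-3\beta},&\theta=n^{-1/4-\beta},& t_1=n^{-1/4};\\[2pt]
\text{\emph{intermediate}:}& d> n^{1/2-3\beta},&\theta=\tfrac1{10}\sqrt{d/n},& t_1=1 .
\end{array}
\]
In both, $d/n\le100\theta^2$, $\theta\le\eta^{12}$ and $n\theta^3\ge n^{1/5}$. We take
\[
u=\bigl((d-1)(1+\theta)\bigr)^{-1/2},\qquad r=(2-\theta^2/4)\sqrt{d-1}.
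\]
The process runs from $m=nd$ down to $m_*$, the largest even integer at most $\sqrt{nd\theta/(10\Lambda)}$. Time is measured by $t=m/nd$, which decreases. We use the following functions of $t$:
\begin{gather*}
\sigma=\frac t{t+\theta},\qquad \rho=1-\sigma,\qquad L=\frac{\sqrt d}{t+\theta},\qquad \psi=\frac{\sigma L^2}m=\frac{\rho^3}{n\theta^3},\\
\phi^2=\min(\sigma,L^2/m),\qquad D=\frac{\rho^2}L+\sqrt{\frac\sigma m}=\frac{\rho^2+\sqrt\psi}{L}.
\end{gather*}
Here $\sigma$ is the intended value of $\tr Y^2/m$. The scales of $\|Y\|$, of $\|Y\|/\sqrt m$ and of a typical $Y_{aa}$ are $L$, $\phi$ and $D$. Note that $\rho^2/L=\theta\rho/\sqrt d$, and that $D$ increases as $t$ decreases.

\begin{lemma}[Scales]\label{lem:scales}
For $m_*\le m\le nd$ we have $1/m=O(\Lambda\sigma)$, $\psi\le\eta^{12}\rho^3$, $\sqrt\rho\,D\le2\rho^2/L$, and
\[
d/n+d/m+m^{-1/2}+\phi\lesssim\eta^6\rho,\qquad D\lesssim\eta^6\rho\sqrt\sigma,\qquad D\lesssim\eta^3u .
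\]
\end{lemma}

\begin{proof}
The first three claims are immediate, and $d/n=O(\theta\rho)$. If $t\ge\theta$, then $\rho\ge\theta/2t$ and $\sigma\ge1/2$. So $d/m\le2\rho/n\theta$, $m^{-1/2}\le2\rho/(\theta\sqrt n)$ and $\phi^2\le2\psi$. If $t<\theta$, then $\rho\ge1/2$, $\phi^4\le\psi$, $d/m_*\lesssim\sqrt\theta$ and $1/m_*\lesssim(n\theta)^{-1/2}$. Next, $D/(\rho\sqrt\sigma)=\theta/\sqrt{d\sigma}+m^{-1/2}/\rho$. Since $\sigma\gtrsim1/m_*$, we have $\theta^2/d\sigma\lesssim\theta^{5/2}\sqrt{n/d}$. This is at most $n^{-1/8}$ in the sparse case and $\theta^{3/2}$ in the intermediate case. Finally $D/u=O(\theta+\sqrt{d/m})$.
\end{proof}

\section{A Potential Function}\label{sec:potential}

In this section we define a potential $\Phi$ on feasible graphs, and the random choice of edge with which we analyze it. For a statistic $F$ and a random admissible pair, write
\[
\cD F=\tfrac m2\,\E[F'-F],\qquad \cV F=\tfrac m2\,\E[(F'-F)^2].
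\]
Thus $\cD t=-t$. Up to relative errors $O(1/m)$, we also have $\cD\sigma=-\sigma\rho$, $\cD\rho=\sigma\rho$ and $\cD L=\sigma L$. We use the product rule for a statistic times a smooth function of $t$. Its $O(1/m)$ corrections are always absorbed by the other errors, because $1/m\lesssim\eta^{12}\rho^2$.

The following theorem is the core of the paper. Its proof is completed in Section \ref{sec:drift}.

\begin{theorem}[The potential barely grows]\label{thm:step}
Suppose the graph is feasible, $m>m_*$ and $\Phi\le1$. Then joining any admissible pair gives a feasible graph, and for the distribution \eqref{eq:dist} below we have $\cD\Phi\le O(\Lambda^{-1/2})$.
\end{theorem}

For each sign, let
\[
\mu_k=\frac{\tr Y^k}m,\qquad \xi=\frac1m\sum_cY_{cc}^2,\qquad \chi=\frac{\mu_1L}{\rho^2},\qquad y=\frac{\mu_2/\sigma-1}{\rho}.
\]
Also let $\omega=\tr(Y_+Y_-)/m$, $\Delta=\Lambda(1+\sqrt{dt})$, $R=10K^2$, and $\bar\chi=\min\{1,(4t/t_1-2)_+\}$. The last function falls from $1$ to $0$ inside the \emph{window} $t_1/3\le t\le4t_1/5$. The potential $\Phi$ is the sum of the following nonnegative terms, each taken for both signs if it depends on the sign:
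\begin{align*}
F_1&=n^{-2}\textstyle\sum_v\cosh\bigl((\delta_v-dt)/\Delta\bigr),& F_2&=n^{-3}\textstyle\sum_cn^{3Y_{cc}/u},\\
F_3&=tn^{-3}\textstyle\sum_c(1+Z_c)^R,& F_4&=t^{1/(2K^2)}\xi/(n^{1/K}D^2),\\
F_5&=(\chi/\Lambda^8)^2,& F_6&=(\chi-\bar\chi)_+^2/\eta^2,\\
F_7&=\mu_2/(\Lambda\sigma),& F_8&=(\Lambda y)_+^2,\\
F_9&=(\mu_2+\mu_3)/(\Lambda^2L),& F_{10}&=\mu_K/(\Lambda^{2K}L)^{K-2},\\
F_{11}&=(\Lambda y)^2,& F_{12}&=4(\mu_3/L-1)^2,\\
F_{13}&=\bigl(\mu_4/(6L^2+\Lambda^6L)-1\bigr)_+^2,& F_{14}&=\Lambda^2(\omega-2t)_+^2 .
\end{align*}
We include $F_8$ only while $\sigma\ge\Lambda^{-2}$. We include $F_{11},\dots,F_{14}$ only in the \emph{opening phase}, by which we mean the sparse case with $t\ge t_1/3$. Dropping a term can only decrease $\Phi$.

Until the end of Section \ref{sec:drift} we assume the hypotheses of Theorem \ref{thm:step}. Each term is then at most $1$, which gives
\begin{gather}
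|\delta_v-dt|\le3\Delta\log n,\qquad \delta_v\le\Lambda^2(1+dt),\label{eq:deg}\\
|Y_{ab}|\le3u,\qquad Z_c\le\Lambda,\qquad \xi\lesssim D^2,\qquad |\chi|\le\Lambda^8,\qquad \chi\le\bar\chi+\eta,\label{eq:entries}\\
\mu_2\le\min(1,\ \Lambda\sigma,\ \sigma+2\rho/\Lambda),\qquad \tr|Y|^3\le m\Lambda^2L,\qquad \|Y\|\lesssim L,\qquad \|Y\|^2\lesssim m\phi^2.\label{eq:moments}
\end{gather}
For the bound on $Y_{ab}$ we used $Y_{cc}\le u$ and $Y+uP\succeq0$. By Lemma \ref{lem:step}, it proves the first assertion of Theorem \ref{thm:step}. Since $\rho=O(\eta^{12})$ whenever $\bar\chi>0$, we also have
\begin{equation}\label{eq:mu1}
(\mu_1)_+\|Y\|+|\mu_1|\lesssim\eta\rho,\qquad\text{and}\qquad |\mu_1|\,\|Y\|\lesssim\eta\rho\ \text{ in the opening phase.}
\end{equation}

We now describe the distribution. Let $\cA=S^T(A+I)S$. This is a $0/1$ matrix whose zero entries are the admissible pairs. Let $M_s=\min(Z_s,L^2)$, defined by functional calculus, and let $M=M_--M_+$. Put $\gamma=500m\rho^2/L^3$ inside the window in the sparse case, and $\gamma=0$ otherwise. We choose the ordered pair $(a,b)$ with probability
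\begin{equation}\label{eq:dist}
\frac{\kappa}{m^2}(1-\cA_{ab})(1+\gamma M_{ab})=:\frac{1+E_{ab}}{m^2},
\end{equation}
where $\kappa$ is the normalizing constant. Let $\nu=\max_a\frac1m\sum_b|E_{ab}|$ and $\cE=PEP/m$.

\begin{lemma}[The distribution is nearly uniform]\label{lem:dist}
We have $0\le1+E_{ab}\le2$ and $\nu+|\kappa-1|\lesssim\eta^6\rho$. Moreover,
\[
\|P\cA P\|/m=O\bigl(\Lambda^5(\sqrt d/n+\sqrt d/m)\bigr),\qquad \bigl\|\cE-\tfrac\kappa m(\gamma M-P\cA P)\bigr\|\lesssim n^{-1/4}\rho^2/L .
\]
Consequently $\|\cE\|=O(\Lambda^5(\rho^2/L+\sqrt d/m))$ and $\|\cE\|\,\|Y\|\lesssim\eta^6\rho$.
\end{lemma}

\begin{proof}
We have $M\one=0$, $|M_{ab}|\le2\Lambda$ and $\|M\|\le L^2$. If $\gamma\ne0$, then $\gamma=O(\rho^2/\sqrt d)$ and $\rho\le3n^{-\beta}$. The row sums of $\cA$ are $\lesssim d(1+dt)=m(d/m+d/n)$. This proves the first sentence.

By \eqref{eq:deg}, the compression of $\delta\delta^T/m$ to $\one^\perp$ has norm at most $\Lambda^3$: use $\max_v\delta_v$ as the bound if $dt\le1$, and $9n\Delta^2\log^2n/m$ otherwise. Feasibility then shows that the compression of $A$ has norm at most $r+\Lambda^3$. Since $P\cA P=X^T(A+I)X$ and $\|X\|^2\le\max_v\delta_v$, the bound on $P\cA P$ follows.

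The remaining part of $\cE$ is $-\kappa\gamma P(\cA\circ M)P/m$, where $\circ$ is the entrywise product. Its norm is $\lesssim\gamma d(1+dt)/m=O(t^2+dt^3)\rho^2/L$, and $t^2+dt^3=O(n^{-1/4})$ when $\gamma\neq0$. For the last claim, note that $\sqrt dL/n=O(\theta\rho)$ and $\sqrt d\,\|Y\|/m\lesssim\phi$, and that $\gamma\|M\|/m=O(\rho^2/L)$.
\end{proof}

\begin{lemma}[Degrees stay balanced]\label{lem:F1}
$\cD F_1\le O(\Lambda^{-1/2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:deg}, $(A\delta)_v=dt(d-dt)+O(d\Delta\log n)$ for every $v$. Using also $M\one=0$, the row sums of $(1-\cA_{ab})(1+\gamma M_{ab})$ agree up to $O(d\Delta\log n)$. So $v$ is an endpoint of the new edge with probability $(2\delta_v/m)(1+O(d\Delta\log n/m))$.

Let $x=\delta_v-dt$. Then $\cD x+x$ is $\Delta$ times a negligible quantity, and $\cV x=O(\Delta^2\log n/\Lambda)$. As $0\ge\cD\Delta\ge-\Delta$, the main part of the drift of $x/\Delta$ points toward $0$. Its increments are at most $1$, so Taylor's formula gives $\cD\cosh(x/\Delta)\le O(\log n/\Lambda)\cosh(x/\Delta)$.
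\end{proof}

\section{Steering}\label{sec:steer}

We will see in Lemma \ref{lem:low} that the departure of \eqref{eq:dist} from uniformity acts on $\chi$ through the force
\[
f=s\,\frac{L}{m\rho^2}\tr(\cE Z).
\]
In this section we show that this force has the right direction for both signs.

\begin{theorem}[Steering]\label{thm:steer}
For both signs, $|f|\le\Lambda^6$ and $f\le\eta^2$. Inside the window, $f\le-4$.
\end{theorem}

The proof uses one lemma for each case.

\begin{lemma}[The two ends can be pushed separately]\label{lem:sparse}
In the sparse case, inside the window, $-s\tr(MZ_s)\ge mL^2/100$.
\end{lemma}

\begin{proof}
The left side is $\tr(M_sZ_s)-\tr(M_{-s}Z_s)$. The terms $F_{12}$ and $F_{13}$ give $\mu_3\ge L/2$ and $\mu_4\le13L^2$. Apply Cauchy--Schwarz to the eigenvalues of $Y_s$, using $x^6=x^2\min(x^2,L^2)\cdot\max(x^2,x^4/L^2)$. We obtain
\[
(mL/2)^2\le\tr(M_sZ_s)\cdot m(\mu_2+\mu_4/L^2),\qquad\text{so}\qquad \tr(M_sZ_s)\ge mL^2/56 .
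\]
Next, $|Y_\pm|\preceq Y_\pm+2uP$, and $F_{14}$ gives $\omega\le2t+1/\Lambda$. Hence $\tr(|Y_+||Y_-|)=O(u^2+1/\Lambda)m$. By H\"older's inequality, with $M_{-s}\preceq L|Y_{-s}|$ and $M_{-s}\preceq L^2I$,
\[
\tr(M_{-s}Z_s)\le\tr(M_{-s}|Y_s|)^{2/3}\tr(M_{-s}Y_s^4)^{1/3}=O\bigl((u^2+1/\Lambda)^{2/3}\bigr)mL^2 .\qedhere
\]
\end{proof}

\begin{lemma}[Simplicity pushes both ends]\label{lem:inter}
In the intermediate case, if $t\ge n^{-\beta}$, then
$s\tr(\cA Z_s)\ge(dt)^2um\,(1-t-O(\eta^{10}))$.
\end{lemma}

\begin{proof}
Write $\iota=\eta^{10}$ and $\bar\delta=dt\ge n^{1/2-4\beta}$. All $n\times n$ matrices in this proof are compressed to $\one^\perp$. By \eqref{eq:deg}, $\|\Sigma-\bar\delta I\|\le\iota\bar\delta$. Let $\Gamma=(1-u^2)\Sigma^{1/2}Q^{-1}\Sigma^{1/2}$ and $U=\Sigma^{-1/2}X$. Then $UU^T=I$ and $Y=U^T\Gamma U-uP$, so
\[
\tr(\cA Z)=\tr\bigl(\Sigma^{1/2}(A+I)\Sigma^{1/2}(\Gamma-uI)^2\bigr).
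\]
We have $sA=rI-u\Sigma-Q+O(\Lambda^3)$ in norm, $\|Q\|\le2r$, and $r-u\bar\delta=\sqrt d(2-t+O(\iota))$. Therefore
\[
s\,\Sigma^{1/2}(A+I)\Sigma^{1/2}=\bar\delta\sqrt d\,(2-t)I-\bar\delta^2\Gamma^{-1}+O(\iota\bar\delta\sqrt d)
\]
in norm. The eigenvalues of $\Gamma$ are at least $\bar\delta/3r\ge u/\iota$. It follows that
\[
s\tr(\cA Z)\ge\bar\delta\sqrt d\,(2-t-O(\iota))\tr\Gamma^2-\bar\delta^2(1+O(\iota))\tr\Gamma .
\]
Now use $\tr\Gamma^2\ge(\tr\Gamma)^2/n$ and $\tr\Gamma=m\mu_1+u(m-1)=um(1+O(\iota))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steer}]
The bound $|f|\le\|\cE\|\mu_2L/\rho^2\le\Lambda^6$ follows from Lemma \ref{lem:dist}. By the same lemma, the contribution of $\cA$ to $f$ has absolute value
\[
\lesssim\Bigl(\frac{\sqrt d}n+\frac{\sqrt d}m\Bigr)\frac{\sigma L}{\rho^2}=\frac{dt+1}{n\theta^2}.
\]
This is $O(n^{-\beta})$ in the sparse case, and also in the intermediate case when $t<n^{-\beta}$. In the sparse window, Lemma \ref{lem:sparse} shows that $\gamma M$ contributes at most $-5\kappa$. In the intermediate case with $t\ge n^{-\beta}$, Lemma \ref{lem:inter} gives $f\le-99t^2(1-t)+O(\eta^{10})$, which is below $-4$ in the window.
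\end{proof}

\section{Drift Estimates}\label{sec:drift}

We now bound the drift of the remaining terms of $\Phi$. Inverting a $2\times2$ matrix gives
\begin{equation}\label{eq:T}
T_{ab}=s+O(|Y_{ab}|+|Y_{aa}Y_{bb}|+1/m),\qquad T_{aa}=Y_{bb}+O(|Y_{bb}Y_{ab}|+Y_{bb}^2+1/m).
\end{equation}
The point of \eqref{eq:T} is that $T_{aa}$ is small on average over $b$, for every fixed $a$. Its mean square over $b$ is $O(\xi+m^{-2})\lesssim D^2$. The mean squares over $b$ of $Y_{ab}$ and $Z_{ab}$ are $\lesssim1/m$ and $\lesssim\phi^2$.

The expectation of a nonnegative quantity is at most twice its uniform average. By Schur's test, $\E\,g(a)h(b)$ differs from the product of the uniform averages by at most $\nu$ times the product of the root mean squares. We use these facts and Lemma \ref{lem:scales} without further comment. The trace norm and Frobenius norm are written $\|\cdot\|_1$ and $\|\cdot\|_F$.

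\subsection{Traces}

\begin{lemma}[Linear terms]\label{lem:linear}
If $B$ is symmetric and $B\one=0$, then
\[
\tfrac12\E\tr(TB_e)=\frac{\mu_1\tr B+s\tr(\cE B)}m+O\Bigl(\Bigl(\frac{\eta^2\rho^2}L+\frac1m\Bigr)\frac{\|B\|_1}m+\frac{\sqrt{\mu_2}\,\|B\|_F}{m^{3/2}}\Bigr).
\]
In particular, if $\|B\|_1\le x\|Y\|$ and $\tr B\ge-x$, then $\E\tr(TB_e)\lesssim\eta\rho x/m$. In the opening phase, the first hypothesis alone gives this bound on the absolute value.
\end{lemma}

\begin{proof}
We have $\tr(TB_e)=2T_{ab}B_{ab}+T_{aa}B_{aa}+T_{bb}B_{bb}$ and $\E B_{ab}=\tr(\cE B)/m$. By Cauchy--Schwarz,
\[
\E|T_{ab}-s||B_{ab}|=O\bigl(\sqrt{\mu_2/m}+\xi+1/m\bigr)\|B\|_F/m .
\]
For fixed $a$,
\[
\frac1m\sum_b(1+E_{ab})T_{aa}=\mu_1+O\bigl(\sqrt{\nu\xi}+\sqrt{\Lambda\xi/m}+\xi+1/m\bigr).
\]
The errors that involve $\xi$ are $\lesssim\eta^3\sqrt\rho\,D\lesssim\eta^3\rho^2/L$. As $\sum_a|B_{aa}|\le\|B\|_1$, the formula follows. Its consequences follow from \eqref{eq:moments}, \eqref{eq:mu1} and $\|\cE\|\|Y\|\lesssim\eta^6\rho$.
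\end{proof}

\begin{lemma}[Low moments]\label{lem:low}
We have $\cD\chi=(\mu_2-\sigma)\chi+f+O(\eta^2)$ and $\cV\chi\lesssim\eta^{12}$. For $k=2,3,4$ we have $\cV\mu_k\lesssim\eta^{12}\rho^2\sigma L^{2k-4}$, and up to an additive error $\lesssim\eta\rho\sigma L^{k-2}$,
\[
\cD\mu_2\le\mu_2^2-\mu_2,\qquad \cD\mu_3\le(3\mu_2-2)\mu_3,\qquad \cD\mu_4\le(4\mu_2-3)\mu_4+2\mu_3^2+O(\Lambda^4).
\]
In the opening phase the first two are equalities up to the same error.
\end{lemma}

\begin{proof}
Let $\partial_k=\tr Y'^k-\tr Y^k$. Then $\mu_k'-\mu_k=(\partial_k+2\mu_k)/(m-2)$, so $\cD\mu_k=\frac m{m-2}(\frac12\E\partial_k+\mu_k)$.

For $k=1$, Lemma \ref{lem:trace} gives
\[
\partial_1=\tr(TZ_e)-sT_{ab}(Y_{aa}+Y_{bb})-s(T_{aa}+T_{bb})Y_{ab}.
\]
Apply Lemma \ref{lem:linear} to the first term. Since $\|Z\|_F\le\|Y\|\sqrt{m\mu_2}$, the errors there are $O(\eta^2\rho^2/L)$ plus terms $\lesssim\psi/L$. The other two terms have mean $-2\mu_1+O(\nu\sqrt\xi+\xi+\mu_2/m+m^{-2})$. Thus
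\[
\cD\mu_1=\mu_1\mu_2+s\tr(\cE Z)/m+O(\eta^2\rho^2/L).
\]
Also $\cV\mu_1\lesssim(\sigma\phi^2+D^2)/m\lesssim\eta^{12}\rho^4/L^2$. Since $L/\rho^2$ is proportional to $t+\theta$, the claims about $\chi$ follow.

Now let $2\le k\le4$. One term of $\partial_k$ is $k\tr(T(Y^{k+1})_e)$. Its mean is covered by Lemma \ref{lem:linear}, with $x=\tr|Y|^k\lesssim m\sigma L^{k-2}$. To treat the other terms, divide the entries of $(Y^i)_e$ by $L^{i-2}$ when $i\ge2$. All of them are then $\lesssim1$ and have root mean square $\lesssim\sqrt\sigma$. Call the off-diagonal ones \emph{small}, along with all entries of $Y_e$ and of $T-sJ$. Small entries have root mean square $\lesssim\eta^6\rho\sqrt\sigma$.

Expand the other terms into monomials in these entries. A monomial with a small entry has at least one further entry, and carries a factor of at most $L^{k-2}$. By Cauchy--Schwarz its mean is within the stated error. Discarding such monomials replaces $TH_i$ by
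\[
\begin{bmatrix}-z_i(a)&sz_{i+1}(b)\\ sz_{i+1}(a)&-z_i(b)\end{bmatrix},\qquad z_i(a)=(Y^i)_{aa}\ \text{ for }i\ge2,\qquad z_1=0 .
\]
What remains of $\partial_k$ is therefore
\[
-kz_k(a)-kz_k(b)+k\sum_{i=2}^kz_i(a)z_{k+2-i}(b),
\]
plus $O(\Lambda^4)$ when $k=4$. Taking the mean gives the three inequalities.

Finally, $(Y^{k+1})_{ab}$ has mean square $\lesssim\sigma L^{2k-4}\|Y\|^4/m$. Every other monomial of $\partial_k$ has mean square $\lesssim\sigma L^{2k-4}$; for $T_{aa}(Y^{k+1})_{aa}$ this uses $DL\le2$. Hence $\cV\mu_k\lesssim\sigma L^{2k-4}(\phi^4+1/m)$.
\end{proof}

\begin{lemma}[The two signs decorrelate]\label{lem:omega}
In the opening phase, $\cD\omega+\omega+\omega^2$ and $\cV\omega$ are negligible.
\end{lemma}

\begin{proof}
Let $B=Y_+Y_-$, and let $W_\pm$ be the matrix $Y+Y_{\cdot e}TY_{\cdot e}^T$ for each sign. With $C$ as in Lemma \ref{lem:step},
\[
(m-2)\omega'=\tr(W_+W_-)-2\tr\bigl(C(W_+W_-)_e\bigr)+\tr\bigl(C(W_+)_eC(W_-)_e\bigr).
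\]
Here $(W_+W_-)_e=(I+(Y_+)_eT_+)B_e(I+T_-(Y_-)_e)$, and
\[
\tr(W_+W_-)=m\omega+\tr\bigl(T_+(Y_+Y_-Y_+)_e\bigr)+\tr\bigl(T_-(Y_-Y_+Y_-)_e\bigr)+\tr(T_+B_eT_-B_e^T).
\]
The two middle terms have negligible mean by Lemma \ref{lem:linear}. The entries of $B_e$ are at most $\Lambda$, and the off-diagonal ones are small in the sense of the previous proof. Discarding monomials with a small entry leaves
\[
(m-2)\omega'=m\omega-2B_{aa}B_{bb}-2B_{aa}-2B_{bb}.
\]
This gives the drift. The bound on $\cV\omega$ is the same as the one on $\cV\mu_2$.
\end{proof}

\begin{lemma}[A high moment]\label{lem:high}
$\cD F_{10}\le O(1/\Lambda)$.
\end{lemma}

\begin{proof}
Let $\mathcal B=(\Lambda^{2K}L)^{K-2}$ and $\alpha_i(a)=(|Y|^i)_{aa}$. Then $(Y^i)_{ab}^2\le\alpha_i(a)\alpha_i(b)$, and $\alpha_i(a)$ is log-convex in $i$. Define $w$ by $w^{K-2}=1+\alpha_K(a)+\alpha_K(b)$. For $2\le i\le K$, the entries of $(Y^i)_e$ are $O(\Lambda w^{i-2})$. We go through the terms of Lemma \ref{lem:trace} with $k=K$.

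For $j=1$, the term $K\tr(T(Y^{K+1})_e)$ has mean $\lesssim\eta\mu_K$ by Lemma \ref{lem:linear}. The other term is $-K(1+O(u))(\alpha_K(a)+\alpha_K(b))$.

The terms with $j\ge3$ are $O(\Lambda^Kw^{K-3})$. So are those with $j=2$ that contain a factor $J(Y^i)_e$ with $i\ge2$. Their mean is $O(\mathcal B/\Lambda)$ by Jensen's inequality. The terms with $j=2$ and a factor $JY_e$ add $O(u)(\alpha_K(a)+\alpha_K(b))$.

It remains to bound $\frac K2\sum_{i=2}^K\tr(T(Y^i)_eT(Y^{i'})_e)$, where $i'=K+2-i$. For $3\le i\le K-1$ the summand is
\[
O\bigl(\alpha_i(a)\alpha_{i'}(b)+\alpha_i(b)\alpha_{i'}(a)+\Lambda T_{aa}^2\alpha_K(a)+\Lambda T_{bb}^2\alpha_K(b)\bigr).
\]
By log-convexity and \eqref{eq:moments}, the first two products have mean $O(\Lambda^2L\,\mu_K^{(K-3)/(K-2)})=O(\mathcal B/\Lambda)$. For $i=2$ and $i=K$ the summand is at most
\[
(1+O(u))Z_b\,\alpha_K(a)+O\bigl(|Z_{ab}|+\Lambda T_{aa}^2/u\bigr)\alpha_K(a)
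\]
plus the same expression with $a$ and $b$ exchanged. Averaging over $b$ first, every term with a factor $T_{aa}^2$ or $|Z_{ab}|$ has mean $\lesssim\eta\mu_K$, and symmetrically for $T_{bb}^2$.

Altogether $\cD\mu_K\le(K\mu_2-K+2)\mu_K+O(\mathcal B/\Lambda)$. Since $\mu_2\le\sigma+2/\Lambda$, the coefficient is less than $(K-2)\sigma$, which is the logarithmic growth rate of $\mathcal B$.
\end{proof}

\subsection{Diagonal Entries and Rows}

Fix a free half-edge $c$, and let $y_c$ be column $c$ of $Y$. Put
\[
v=y_c+\frac{y_a+y_b}{m-2},\qquad x=(Y_{ca},Y_{cb})^T,\qquad \tilde x=(Z_{ca},Z_{cb})^T .
\]
If $c\notin e$, then $v$ is $Y$ applied to column $c$ of $P'$. Lemma \ref{lem:step} then gives $Y'_{cc}=Y_{cc}+h_c$ and $Z'_c\le Z_c+g_c$, where $Z_c+g_c$ is the squared norm of $v+Y_{\cdot e}Tv_e$ outside the coordinates $e$. Expanding,
\begin{align}
h_c&=x^TTx+O\bigl((|x|+1/m)/m\bigr),\label{eq:h}\\
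g_c&=2x^TT\tilde x+x^T\bigl(TZ_eT-(I+TY_e)(I+Y_eT)\bigr)x+O\bigl(\Lambda(|x|+|\tilde x|+1/m)/m\bigr).\label{eq:g}
\end{align}
We define $h_c$ and $g_c$ by the same expressions when $c\in e$. Keeping those indices can only increase $F_2'$ and $F_3'$.

\begin{lemma}[Diagonal entries]\label{lem:diag}
$\cD F_2$ and $\cD F_4$ are at most $O(1/\Lambda)$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:linear} with $B=y_cy_c^T$, and \eqref{eq:T}, give
\begin{align*}
\tfrac m2|\E h_c|&=O\Bigl(Z_c\bigl(|\mu_1|+\|\cE\|+\rho^2/L+\sqrt{\mu_2/m}\bigr)+\sqrt{Z_c/m}+\Lambda/m\Bigr),\\
\tfrac m2\E h_c^2&=O\bigl(Z_c^2/m+u^2Z_c\,\xi+\Lambda/m^2\bigr).
\end{align*}
For every $c$, the first is $\lesssim\eta^3u$ and the second is $\lesssim\eta^6u^2$. Let $\zeta=3h_c\log n/u$. As $h_c=O(u^2)$, we have $|\zeta|\le\log\Lambda$, so $e^\zeta\le1+\zeta+\Lambda\zeta^2$. This bounds $\cD F_2$.

The root mean square of $Z_c$ is at most $\Lambda\sqrt\sigma$. So the first line has root mean square at most $\Lambda^{10}D$ over $c$, and the second has mean at most $\Lambda^4D^2+O(u^2\xi)$. The two removed indices satisfy
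\[
\sum_{c\in e}(Y_{cc}+h_c)^2\ge Y_{aa}^2+Y_{bb}^2-O(u)\bigl(\|Y_e\|^2+m^{-2}\bigr).
\]
Their removal therefore offsets the change of normalization from $m$ to $m-2$, and we obtain
\[
\cD\xi\le O(u+\nu)\,\xi+O\bigl(\Lambda^{10}D\sqrt\xi+\Lambda^4D^2\bigr).
\]
The first coefficient is less than $1/(2K^2)$, and $D$ increases along the process. Hence $\cD F_4\le O(\Lambda^{10}n^{-1/(2K)})$.
\end{proof}

\begin{lemma}[Rows]\label{lem:rows}
$\cD F_3\le0$.
\end{lemma}

\begin{proof}
Write $z_c=1+Z_c$, and let $\zeta_j$ be the average of $z_c^j$. Since $R$ is even,
\[
(z_c+g_c)^R\le z_c^R+Rz_c^{R-1}g_c+O\bigl(z_c^{R-2}g_c^2+g_c^R\bigr).
\]

We first show that $\frac m2\E g_c\lesssim\eta$. For the first term of \eqref{eq:g}, apply Lemma \ref{lem:linear} to $B=y_c(Yy_c)^T+(Yy_c)y_c^T$. The error term of \eqref{eq:g} contributes $\lesssim\phi+m^{-1/2}$. By \eqref{eq:T}, the middle term is
\[
Y_{ca}^2(Z_b-1)+O(\Lambda)\Bigl(Y_{ca}^2\bigl(|Y_{ab}|+|Y_{bb}|+\tfrac1m\bigr)+|Y_{ca}Y_{cb}|\bigl(|Z_{ab}|+\|Y_e\|+\tfrac1m\bigr)\Bigr)
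\]
plus the same with $a$ and $b$ exchanged. It contributes $Z_c(\mu_2-1)\le0$ and a negligible error.

Next we bound the remainder. Up to a constant factor and the exchange of $a$ and $b$, $|g_c|$ is at most the sum of
\begin{gather*}
G_1=Y_{ca}^2z_b,\qquad G_2=|Y_{ca}|(|Y_{bb}|+1/m)(z_a+z_c),\\
G_3=|Y_{cb}Z_{ca}|+Y_{ca}^2|Z_{ab}|+|Y_{ca}Y_{cb}|(z_a+z_b)+\Lambda^2/m .
\end{gather*}
We estimate $m^{-2}\sum_{a,b,c}(z_c^{R-2}G_i^2+G_i^R)$ for each $i$.

For $i=1$, use $Y_{ca}^2\le9u^2$ and $\sum_aY_{ca}^2\le z_c$. The result is $O(u^2)(\zeta_{R-1}\zeta_2+\zeta_R)$. This is $O(u^2)\zeta_R$, since $\zeta_{R-1}\zeta_2\le\zeta_R\zeta_1\le2\zeta_R$.

For $i=2$, the summand is $O(Y_{ca}^2(Y_{bb}^2+m^{-2})(z_a^R+z_c^R))$, which gives $O(\Lambda(\xi+m^{-2}))\zeta_R$.

For $i=3$, we have $G_3=O(z_a+z_b+z_c)$, so the summand is $O(G_3^2(z_a^R+z_b^R+z_c^R))$. The sum of $G_3^2$ over any two of the three indices is $\lesssim1+\|Y\|^2\lesssim\eta m$. This gives a negligible multiple of $\zeta_R$.

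Thus $\cD\sum_cz_c^R\le\frac12\sum_cz_c^R$, and the factor $t$ in $F_3$ outweighs this growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Lemmas \ref{lem:F1}, \ref{lem:high}, \ref{lem:diag} and \ref{lem:rows} handle $F_1,\dots,F_4$ and $F_{10}$. For the rest we use Lemma \ref{lem:low} and the inequalities $\cD x^2\le2x\cD x+\cV x$ and $\cD x_+^2\le2x_+\cD x+\cV x$. In each case the contribution of $\cV$ is negligible. For $F_8$ this uses $\sigma\ge\Lambda^{-2}$.

By Theorem \ref{thm:steer} and $\mu_2-\sigma\le2/\Lambda$, we have $\cD F_5\le O(1/\Lambda)$. For $F_6$, suppose that $\bar\chi<\chi\le\bar\chi+\eta$. Then $(\mu_2-\sigma)\chi\le2\rho(\bar\chi+\eta)/\Lambda=O(\eta/\Lambda)$. Also $f-\cD\bar\chi\le\eta^2$, because $-\cD\bar\chi$ is at most $4$ in the window and vanishes outside it. So $\cD F_6\le O(1/\Lambda)$.

Up to negligible errors,
\[
\cD(\mu_2/\sigma)\le(\mu_2-\sigma)\mu_2/\sigma,\qquad \cD y\le\sigma\rho y^2,
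\]
with equality in the opening phase. This handles $F_7$, $F_8$ and $F_{11}$. For $F_9$, note that $(3\mu_2-2)\mu_3\le(\sigma+2/\Lambda)(\mu_2+\mu_3)+O(1)$, since $\mu_2\le1$ and $\mu_3\ge-\mu_2$. As $\cD L=\sigma L$, we get $\cD F_9\le O(1/\Lambda)$.

In the opening phase $\mu_2=1-O(\rho)$ and $\rho$ is negligible. So $\cD(\mu_3/L)$ is negligible, which handles $F_{12}$. Put $\mathcal B=6L^2+\Lambda^6L$, which grows at rate $\sigma(\mathcal B+6L^2)$. Since $\mu_3\le3L/2$, we have $\cD\mu_4\le\mu_4+5L^2+O(\Lambda^4)$. Hence $\cD(\mu_4/\mathcal B)\le O(\Lambda^{-2})$ whenever $\mathcal B\le\mu_4\le2\mathcal B$, which handles $F_{13}$. Finally, if $\omega>2t$, then $\cD(\omega-2t)\lesssim\eta$ by Lemma \ref{lem:omega}, which handles $F_{14}$.
\end{proof}

\section{Dense Graphs}\label{sec:dense}

When $d$ is close to $n$, the distribution \eqref{eq:dist} is no longer nearly uniform. There is much more room below the Ramanujan bound, however, and a coarser method suffices. We build a graph with a large cyclic symmetry, so that its adjacency matrix splits into small blocks, and run a barrier argument on all the blocks at once.

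\begin{theorem}\label{thm:dense}
Let $n^{1-\beta}\le d\le n/2$ with $nd$ even, and put $p=d/n$. In deterministic polynomial time one can construct a simple $d$-regular graph on $n$ vertices with $\lambda\le(2-p/2)\sqrt{d-1}$.
\end{theorem}

Let $N$ be a prime in $[n^{1/100},2n^{1/100}]$. Let $k$ be the least odd integer with $kN\ge n$, and let $d_1=2\lfloor d/2\rfloor$. Note that $1/p\le N^{1/100}$.

\begin{lemma}[A nearby size and degree]\label{lem:cyclic}
In deterministic polynomial time one can construct a simple $d_1$-regular graph on $kN$ vertices with $\lambda\le(2-2p/3)\sqrt d$.
\end{lemma}

\begin{proof}
For $1\le i\le(k-1)/2$, choose $j_i\in\{j,j+1\}$, where $j=\lfloor d_1/(k-1)\rfloor$, so that
\[
2\sum_ij_i=d_1\qquad\text{and}\qquad 2\sum_ij_i\cos(2\pi\alpha i/k)=O(\sqrt{k\log k})\quad\text{for }0<\alpha<k .
\]
To do this, derandomize independent rounding by conditional expectations \cite{raghavan}, and then change $O(\sqrt{k\log k})$ terms to correct the sum.

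We will choose $N\times N$ zero-one matrices $C_i$ with all row and column sums equal to $j_i$. The vertex set is $\mathbb Z_k\times\mathbb F_N$, and $(i',x)$ is joined to $(i'+i,x')$ when $C_i(x,x')=1$. This graph is simple and $d_1$-regular. With $\zeta=e^{2\pi\sqrt{-1}/k}$, its spectrum is that of the blocks $\sum_i(\zeta^{\alpha i}C_i+\zeta^{-\alpha i}C_i^T)$ for $\alpha\in\mathbb Z_k$. The constant vector gives the eigenvalue $d_1$ when $\alpha=0$, and an eigenvalue of absolute value below $\sqrt d$ otherwise. From now on we restrict to its orthogonal complement, of dimension $\ell=N-1$.

Take a random $C_i$ by applying independent uniform affine permutations of $\mathbb F_N$ to the rows and columns of a fixed circulant. There are fewer than $N^4$ choices. The affine group is $2$-transitive, so Schur's orthogonality relations apply. In a real orthonormal basis, the entries of the restricted $C_i$ have mean zero, are uncorrelated, and have variance $j_i(N-j_i)/\ell^2$. Set
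\[
V=\sum_i\frac{2j_i(N-j_i)}\ell=d\,\bigl(1-p+O(1/N)\bigr),\qquad h_i=\frac{2j_i(N-j_i)}{\ell V}=\Theta(1/k).
\]
For each $\alpha$ and each sign $s$, step $i$ adds $W=s(\zeta^{\alpha i}C_i+\zeta^{-\alpha i}C_i^T)/\sqrt V$ to a running sum $B$. It also adds $h=h_i$ to a barrier $z$. We start from $B=0$ and $z=1+p/4$, and so end at $z=2+p/4$. For Hermitian $F$ and $G$,
\begin{equation}\label{eq:cov}
\E\tr(FWGW)=\frac h\ell\bigl(\tr F\tr G+\cos(4\pi\alpha i/k)\tr(FG^T)\bigr),\qquad \E\tr(FW)^2\le\frac{2h}\ell\|F\|_F^2 .
\end{equation}

Let $G=(zI-B)^{-1}$ and $g_q=\tr G^q/\ell$. While $G\succ0$ and $g_1<1$, define
\[
\Psi=\tfrac1{12}\log g_4-\log(1-g_1).
\]
We claim that $C_i$ can be chosen so that these conditions persist and $\sum_{\alpha,s}n^\Psi$ does not increase. Initially $\Psi\le\log(8/p)$, so by induction we may assume $\Psi\le\log(8/p)+1$ for all $\alpha$ and $s$. Positivity for both signs gives $G\succeq I/6$. Therefore
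\[
1/(1-g_1)=O(1/p),\qquad g_4=O(p^{-12}),\qquad \|G\|=O(N^{0.28}).
\]
As $\|W\|=O(N/\sqrt k)$, every choice of $C_i$ preserves the two conditions and changes $\Psi$ by less than $1/\log n$. Expand $g_1$ and $g_4$ to second order in $W$; the remainders are $O(h/N)$. By \eqref{eq:cov} and $g_3^2\le g_2g_4$,
\begin{align*}
\E[g_1'-g_1]&=-hg_2(1-g_1)+O(hg_2N^{-0.7}),\\
\E[g_4'-g_4]&\le h\bigl(4g_1g_5+4g_2g_4+2g_3^2-4g_5\bigr)+O(hg_4N^{-0.44})\le6hg_2g_4+O(hg_4N^{-0.44}),\\
\E(g_q'-g_q)^2&=O(hg_q^2N^{-0.44})\qquad(q=1,4).
\end{align*}
Hence $\E(\Psi'-\Psi)^2=O(hN^{-0.4})$ and $\E[\Psi'-\Psi]\le-hg_2/3\le-h/108$. It follows that $\E\,n^{\Psi'}\le(1-h)\,n^\Psi$, which proves the claim. The factor $1-h$ leaves room to compare the candidates using polynomially many bits.

At the end every restricted block has norm at most $(2+p/4)\sqrt V\le(2-2p/3)\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
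Delete $kN-n<2N$ vertices from the graph of Lemma \ref{lem:cyclic}. The remaining adjacency matrix $A$ satisfies $\|A-\frac{d_1}{kN}\one\one^T\|\le(2-2p/3)\sqrt d$, and each degree falls short of $d$ by at most $2N+1$.

While some deficit remains, take two missing half-edges, at vertices $a$ and $b$, possibly equal. Choose a surviving edge $xy$ of $A$ such that $x,y\notin\{a,b\}$, the pairs $ax$ and $by$ are non-edges, and neither $x$ nor $y$ has been chosen $100N$ times. Replace $xy$ by $ax$ and $by$.

There are at most $2nN$ such operations, so $x$ and $y$ each have at least $n/3$ candidates. By the norm bound, $A$ has at least $pn^2/10-2n\sqrt d>4nN$ ordered adjacent pairs between the two candidate sets. So a suitable edge always exists. The operations change $O(N)$ entries in each row of $A$, and hence change the norm by $O(N)=o(p\sqrt d)$.
\end{proof}

\section{Ramanujan Graphs}\label{sec:final}

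We now put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\beta=\min(\epsilon/4,10^{-4})$.

Suppose first that $d\le n^{1-\beta}$, and start from the empty graph. Then $Q_\pm=(r-ud)I\succ0$. Since $1/u+(d-1)u-r=\sqrt{d-1}\,\theta^2(1/2+O(\theta))$,
\[
g:=\frac{1-u^2}{r-ud}=u+u\theta^2\bigl(\tfrac12+O(\theta+u^2)\bigr).
\]
The matrices $Y_+$ and $Y_-$ are equal and have constant diagonal. Their eigenvalues are $gd-u$ with multiplicity $n-1$, $-u$ with multiplicity $nd-n$, and $0$. Therefore
\begin{gather*}
\chi=\tfrac12+O\bigl(\theta+u^2+1/n\theta^2\bigr),\qquad \mu_2=\omega=\sigma(1+O(\theta^2)),\\
\mu_3=L(1+O(\theta+u^2)),\qquad \mu_4\le2L^2,\qquad \mu_K\le2L^{K-2}.
\end{gather*}
Substituting these values shows that $\Phi\le1/2$.

At each step, evaluate $\Phi'$ to within $n^{-3}$ for every admissible pair, and join a pair with the least computed value. By Theorem \ref{thm:step}, as long as $\Phi\le1$ this increases $\Phi$ by at most $O(\Lambda^{-1/2}/m)+2n^{-3}$. The total increase is $O(\Lambda^{-1/2}\log n)$, so we reach $m=m_*$ with $\Phi\le1$. At that point
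\[
\|Y_\pm\|^2\le m_*\Lambda\sigma\le\Lambda m_*^2/(nd\theta)\le1/10 .
\]
By \eqref{eq:deg} and Lemma \ref{lem:scales}, we also have $(d+1)\max_v\delta_v\le m_*/10$. Lemma \ref{lem:complete} now produces a simple $d$-regular graph with
\[
\lambda<(2-\theta^2/4)\sqrt{d-1}\le\bigl(2-n^{-1/2-4\beta}\bigr)\sqrt{d-1}.
\]

For the running time, replace $u$ and $r$ by rationals within $n^{-10}$ that have $O(\log n)$ bits. This affects none of the estimates. The matrices $Y_\pm$ are then computed exactly from the current graph by Gaussian elimination, and $\Phi$ is an explicit elementary function of their entries. There are at most $n^2$ steps, each with at most $n^4$ candidates. The constants $K$ and $R$ affect the cost only by a constant factor.

If $n^{1-\beta}<d\le n/2$, apply Theorem \ref{thm:dense}.

Finally, suppose $d>n/2$, and let $d'=n-1-d$. We output the complement of a $d'$-regular graph $G'$, which has $\lambda\le\lambda(G')+1$. If $d'\le\sqrt d$, any $d'$-regular circulant will do. Otherwise, after squaring $d_0$, the previous cases apply to $d'$. They give $\lambda(G')\le\sqrt n$ if $d'\le n/4$, and $\lambda(G')\le\frac{15}8\sqrt{d'}$ if $d'>n/4$. In every case $\lambda(G')+1\le1.9\sqrt{d-1}$.
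\end{proof}

\end{document}
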